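\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\tip}[1]{\langle\!\langle #1\rangle\!\rangle}
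\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Outlier-Robust Clustering of Nonlinear Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm for clustering mixtures of \emph{nonlinear} generative models in the presence of adversarial outliers. A component may be the image of a Gaussian under any polynomial map of fixed degree, with no assumption on its coefficients, rank or conditioning. The Gaussian may also first pass through a smooth well-conditioned map, such as a neural network. The algorithm tells two components apart whenever the mean square of some low-degree polynomial differs between them by a large constant factor. If each component supplies an $\alpha$ fraction of the data, it reaches error $\eta$ with $n=(m+d)^{\poly(1/\alpha\eta)}$ samples and $n^{O(1)}$ time, where $m$ and $d$ are the latent and ambient dimensions. The outliers may form a majority.

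Earlier algorithms that allow arbitrary conditioning handle affine images of special distributions, separated in their first two moments. Our theorem covers curved manifolds of any dimension, and it clusters polynomial normalizing flows under total variation separation alone. Gaussian mixtures are the case of degree one. We also list-decode all low-degree moments of a component to within a constant factor, with a list of size $2/\alpha$.

The standard certificates of anti-concentration do not exist even for the cube of a Gaussian. We replace them with a differential inequality along the Ornstein--Uhlenbeck semigroup. It yields a sum-of-squares proof of a Carbery--Wright type inequality whose degree is \emph{four}, whatever the accuracy and whatever the degree of the polynomial.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Outlier-robust clustering of Gaussian mixtures is by now well understood. Bakshi and Kothari~\cite{BK20} and Diakonikolas, Hopkins, Kane and Karmalkar~\cite{DHKK20} showed that a fixed number of Gaussians can be clustered in polynomial time once they are separated in total variation (TV) distance. These results became the first step in robustly learning arbitrary Gaussian mixtures~\cite{LM21,BDJKKV22}. Ivkov and Kothari~\cite{IK22} then allowed a majority of outliers. All of these algorithms permit arbitrary, even singular, covariances, so they include subspace clustering and mixed linear regression as special cases.

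In this paper we ask whether such guarantees depend on the clusters being flat. The standard nonlinear model of a cluster is a Gaussian pushed through a map. Its support can be a curved manifold of large dimension, its tails can be heavier than exponential, and two clusters can differ only in their higher moments. We show that polynomial-time robust clustering survives all of this.

\paragraph{Clustering all Polynomial Generative Models.}
A central aim of~\cite{BK20} was to identify the distributions for which efficient clustering is possible. Their answer was a list of properties with low-degree sum-of-squares (SoS) certificates, the most restrictive being anti-concentration. They verified the list for Gaussians and for affine images of the uniform distribution on the sphere. Later work reached some product distributions and $L_p$ balls in quasi-polynomial time~\cite{BKRTV24}. Polynomial images of Gaussians do not satisfy these hypotheses. Algorithms that learn their parameters need smoothing and structural assumptions, even for one component and no outliers~\cite{CLLZ23}.

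Our algorithm never learns the generating maps. It finds a constant number of polynomials that reveal the clusters. To our knowledge, no such result was known even for two arbitrary quadratic images of Gaussians.

\paragraph{Techniques.}
The certificates of~\cite{KKK19,RY20,BK20} approximate the indicator of a short interval by a univariate polynomial, so their degree grows as the interval shrinks. For nonlinear components this method fails at every degree (Section~\ref{sec:overview}). We prove instead that a polynomial which is small on a subset of the sample has a small gradient on that subset, and then we iterate. The proof is linear in the polynomial and linear in the subset before it takes squares. It therefore has degree four, and higher accuracy costs only more samples.

\subsection{Our Results}

\paragraph{Outlier-Robust Clustering of Generative Models.}
We begin with the components, the notion of separation and the adversary.

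\begin{definition}[Generative Model]\label{def:model}
Let $\kappa\ge1$. A $C^2$ map $\Psi:\R^m\to\R^\ell$ is \emph{$\kappa$-regular} if for every $z\in\R^m$ and every unit vector $v\in\R^\ell$,
\[
\kappa^{-1}\le |\nabla\ip{v,\Psi}(z)|\le\kappa,\qquad \norm{\nabla^2\ip{v,\Psi}(z)}_F\le\kappa .
\]
An \emph{$(r,\kappa)$-generative model} with latent dimension $m$ is the law of $F(\Psi(z))$, where $z\sim\mathcal N(0,I_m)$, the map $\Psi$ is $\kappa$-regular, and $F:\R^\ell\to\R^d$ is any polynomial map of degree at most $r$.
\end{definition}

The identity is $1$-regular, so every polynomial image of a Gaussian is covered with $\kappa=1$. The map $\Psi$ makes the class nonparametric. It can be, for example, a bounded-depth network of any width with well-conditioned layers and smooth leaky activations (Section~\ref{sec:regular}). Nothing is assumed about $F$ beyond its degree.

For a polynomial $q$ on $\R^d$, write $\norm q_P=(\E_{y\sim P}\,q(y)^2)^{1/2}$.

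\begin{definition}[Polynomial Separation]
Distributions $P$ and $P'$ are \emph{$(p,\Delta)$-separated} if some polynomial $q$ of degree at most $p$ has $\norm q_P>\Delta\norm q_{P'}$ or $\norm q_{P'}>\Delta\norm q_P$.
\end{definition}

\begin{definition}[Contaminated Sample]\label{def:contam}
For each $j\le k$, let $X_j$ consist of $n$ independent draws from $P_j$. An adversary sees these draws and chooses disjoint sets $I_1,\dots,I_k\subseteq[n]$, each of size at least $\alpha n$. It fills the positions in $I_j$ with points of its choice from $X_j$, using each draw at most once, and fills all other positions arbitrarily. The result $y_1,\dots,y_n$ is an \emph{$\alpha$-contaminated sample}.
\end{definition}

This model includes unequal weights, strong contamination, a majority of outliers, and truncation of each component to an unknown set of constant probability.

\begin{theorem}[Main Result, Outlier-Robust Clustering of Nonlinear Mixtures]\label{thm:main}
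For all $p,r\ge1$ there is a constant $C$ with the following property. Let $\alpha,\eta\in(0,1/2]$ and $\lambda=\kappa/(\alpha\eta)$. Let $P_1,\dots,P_k$ be $(r,\kappa)$-generative models on $\R^d$ with latent dimension at most $m$. There is an algorithm that takes an $\alpha$-contaminated sample of size $n\ge(m+d)^{\lambda^C}$, runs in time $n^{O(1)}$, and with probability at least $0.99$ outputs at most $2/\alpha$ subsets of $[n]$ such that:
\begin{enumerate}
\item for every $j$, one of the subsets contains a $1-\eta$ fraction of $I_j$;
\item if $P_i$ and $P_j$ are $(p,\lambda^C)$-separated, then no subset contains more than an $\eta$ fraction of both $I_i$ and $I_j$.
\end{enumerate}
Suppose further that all pairs are $(p,\lambda^C)$-separated and that at most $\alpha n/4$ indices lie outside $\bigcup_jI_j$. Then the algorithm also outputs a partition $\hat C_1,\dots,\hat C_k$ of $[n]$ with $|\hat C_j\cap I_j|\ge(1-\eta)|I_j|$ for all $j$, up to relabeling.
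\end{theorem}

The exponent in $n^{O(1)}$ is an absolute constant. The algorithm is given $p,r,\kappa,\alpha$ and $\eta$, but not $k$.

For invertible maps, our separation condition follows from the weakest statistical one. A \emph{flow of degree $r$} is the law of $F(z)$, where $z\sim\mathcal N(0,I_d)$, $F$ is a bijection of $\R^d$, and both $F$ and $F^{-1}$ are polynomial maps of degree at most $r$. Examples are bounded compositions of invertible affine maps and polynomial coupling layers $(x,x')\mapsto(x,x'+u(x))$.

\begin{corollary}[TV-Separated Flows]\label{cor:tv}
For every $r$ there is a constant $C$ with the following property. Let $\alpha,\eta\in(0,1/2]$. Consider a mixture with weights at least $\alpha$ whose components are all flows of degree $r$, or are all (possibly degenerate) Gaussians. Suppose every two components have TV distance at least $1-\exp(-(\alpha\eta)^{-C})$. Given $n\ge(2d)^{(\alpha\eta)^{-C}}$ samples, of which an adversary has replaced an $\varepsilon\le\alpha/10$ fraction, one can find in time $n^{O(1)}$ a partition that, with probability at least $0.99$, misplaces at most an $\eta$ fraction of the uncorrupted points of each component.
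\end{corollary}

\paragraph{Discussion.}
For Gaussians, Corollary~\ref{cor:tv} matches the $d^{\poly(1/\alpha\eta)}$ running time of~\cite{IK22}. It does so with degree-four relaxations, and it tolerates $\varepsilon=\Theta(\alpha)$ in place of $O(\alpha/k)$.

\emph{Dependence on $\alpha$.} Statistical query algorithms need an exponent that grows polynomially in $1/\alpha$, already for list-decodable linear regression with Gaussian data~\cite{DKPPS21}.

\emph{Dependence on $\varepsilon$.} The error on uncorrupted points does not depend on $\varepsilon$, so the total error is at most $\varepsilon+\eta$.

\emph{Limitations.} Our proof gives a constant $C$ that is exponential in $pr$. We derive polynomial separation from TV separation only for flows. We do not treat general log-concave latent distributions. We work with exact real arithmetic and do not analyze bit complexity (Section~\ref{sec:prelim}).

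\paragraph{List-Decodable Moment Estimation.}
For $S\subseteq[n]$, write $|q|_S^2=\frac1n\sum_{i\in S}q(y_i)^2$.

\begin{theorem}[List-Decoding all Low-Degree Moments]\label{thm:list}
For all $p,r\ge 1$ there is a constant $C$ with the following property. Let $\alpha\in(0,1/2]$, and let $P$ be an $(r,\kappa)$-generative model with latent dimension $m$. Given an $\alpha$-contaminated sample from $P$ of size $n\ge(m+d)^{(\kappa/\alpha)^C}$, an algorithm outputs at most $2/\alpha$ subsets of $[n]$ in time $n^{O(1)}$. With probability at least $0.99$, one of them, $S$, satisfies
\[
(\kappa/\alpha)^{-C}\norm q_P\le|q|_S\le(\kappa/\alpha)^{C}\norm q_P\qquad\text{for all $q$ of degree at most $p$.}
\]
\end{theorem}

Taking $q$ affine gives a multiplicative spectral approximation of the covariance. For Gaussians, \cite{IK22} obtained such an approximation with a list of size $2^{\poly(1/\alpha)}$.

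\paragraph{Anti-Concentration in Degree Four.}
Both theorems rest on the following certificate. Think of $w$ as the indicator of a subset of the sample. The inequality says that $q$ cannot be small on a subset of density noticeably above $\theta$.

\begin{theorem}[Degree-Four Certificate]\label{thm:cert}
For all $p,r\ge1$ there is a constant $C$ with the following property. Let $\theta\in(0,1/2]$, and let $y_1,\dots,y_n$ be independent draws from an $(r,\kappa)$-generative model $P$ with latent dimension $m$, where $n\ge(m+d)^{(\kappa/\theta)^C}$. With probability at least $1-2n^{-1/4}$, there is a set $I$ of at least $n-n^{3/4}$ indices such that
\[
\pE\Big[\frac1n\sum_{i\in I}w_i\norm q_P^2\Big]\le\theta\,\pE\norm q_P^2+(\kappa/\theta)^C\,\pE\Big[\frac1n\sum_{i\in I}w_iq(y_i)^2\Big].
\]
This holds for every degree-four pseudo-distribution that satisfies $w_i^2=w_i$, over $w$ and the coefficients of a polynomial $q$ of degree at most $p$.
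\end{theorem}

\paragraph{Applications.}
Suppose that for each pair of components, some polynomial of degree at most $p$ vanishes on the support of one and not on the support of the other. Then the pair is $(p,\Delta)$-separated for every $\Delta$. Theorem~\ref{thm:main} therefore solves robust \emph{manifold clustering} for such components, however closely the manifolds approach each other. In Theorem~\ref{thm:list}, the polynomials of degree at most $p$ that vanish on $S$ are exactly those that vanish on the support of $P$. So we also recover the low-degree equations of the manifold exactly, up to a short list.

\subsection{Related Works}

The closest works are~\cite{BK20,IK22,BKRTV24}. Certifiable anti-concentration was introduced in~\cite{KKK19,RY20}. The formulation through subset variables, which we use, is that of~\cite{BKRTV24}; their certificates concern linear forms and have degree $O_\theta(\log d)$. Certificates for \emph{upper} bounds on the moments of linear forms are known for Poincar\'e~\cite{KS17}, subgaussian~\cite{DHPT25} and log-concave~\cite{Sto26} distributions. Mixtures in which outliers outnumber a cluster were studied under mean separation in~\cite{DBT24}.

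Several of our steps are borrowed. Alternating between enforcing moment bounds and cutting along a thin direction follows the plan of~\cite{IK22}. The trimming step is the filter of~\cite{DKKLMS16}, and the minimum-norm pseudo-distribution comes from~\cite{KKK19}. The Poincar\'e recursion in Lemma~\ref{lem:regular}(c) follows~\cite{KS17}.

For a single fixed polynomial, anti-concentration is the theorem of Carbery and Wright~\cite{CW01}. It is also known to persist under moment matching~\cite{Kan11a,STW24}, and comparing a polynomial with its successive derivatives is a standard device in that literature~\cite{Kan11b}. Those results treat one polynomial at a time, whereas the algorithm needs a statement about pseudo-distributions over polynomials. Our differential inequality is similar in spirit to the frequency functions used in unique continuation~\cite{Poo96}.

\section{Overview}\label{sec:overview}

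This section is informal, and nothing later depends on it.

\paragraph{One kind of separation.}
The analysis in~\cite{BK20} has three cases, for mean, spectral and Frobenius separation. In each case some polynomial of degree at most two is much smaller on one component than on the other. So it is enough to estimate the quadratic form $q\mapsto\norm q_P^2$ to within a constant factor. The hard part is to locate polynomials that are large on the data but tiny on the component, and this is where anti-concentration is needed.

\subsection{Why univariate certificates fail}
The usual certificate is a polynomial $\psi$ with $\psi(0)=1$ for which $\E\,\psi(q(y))^2$ is small. Let $q(y)$ be the cube of a standard Gaussian. Its law is not determined by its moments~\cite{Ber88}. For such a law, $\E\,\psi(q(y))^2\ge c\,\psi(0)^2$ for a constant $c>0$ and all polynomials $\psi$~\cite{Akh65}. So no degree is large enough. A certificate has to use the geometry of the latent space, and not just the moments of $q(y)$.

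\subsection{From small values to small gradients}
Let $f$ be a function on Gaussian space with bounded second derivatives in $L^2$, and suppose it vanishes on a set with indicator $w$. Let $h$ be $w$ smoothed by the Ornstein--Uhlenbeck semigroup for time $\tau$. Put
\[
\Phi(\tau)=\E\,h^2|\nabla f|^2,\qquad D^2=\E\,|\nabla h|^2|\nabla f|^2 .
\]
Smoothing the identity $fw=0$ gives $fh\approx-2\tau\,\nabla f\cdot\nabla h$. Integration by parts gives $\Phi\approx-2\,\E[fh\,\nabla f\cdot\nabla h]$, and hence $\Phi\lesssim\tau D^2$. But $D^2$ is essentially $-\Phi'$. So $\Phi$ decays like a power of $\tau$. Since $\Phi$ is bounded at tiny times, it is already small at a time when $h$ still records where $w$ was. Thus $\nabla f$ is small on the set.

If $f$ is a polynomial, we repeat the argument until we reach a constant derivative. A constant can be small on the set only if it is small or the set is. Every inequality above compares squares of expressions that are bilinear in $w$ and $f$. The one step that is more than linear algebra is $(\nabla f\cdot\nabla h)^2\le|\nabla f|^2|\nabla h|^2$, and it has a proof of degree four.

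\subsection{From Gaussian space to the sample}
In the algorithm, $w$ is defined only on sample points. We replace it by the polynomial $W$ of large constant degree that has the same low-degree moments. This polynomial is not bounded. We show that it behaves like a bounded function inside conditional expectations (Lemma~\ref{lem:proxy}), and the argument above needs nothing more.

\subsection{Rounding}
We maintain a set $S$ that contains most inliers. Suppose some polynomial is far smaller on the inliers than on $S$. Then a semidefinite program returns a pseudo-distribution over pairs $(w,q)$ with $q$ small on $w$. We condition on $w_i=1$ for a random $i$, which is an inlier with constant probability. The certificate then shows that the conditional mean of $q^2$ is tiny on the inliers. Its large values occupy a constant fraction of the sample, so we can delete them only a constant number of times. This gives a list of constant size. Finally, the logarithms of a few polynomials obtained from the list embed the data so that each cluster has small diameter and separated clusters are far apart.

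\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\cP_t$ for the polynomials of degree at most $t$.

\paragraph{Gaussian space.}
The following facts are standard; see~\cite{Jan97}. Let $\gamma=\mathcal N(0,I_m)$, and let $\Pi_t$ be the orthogonal projection of $L^2(\gamma)$ onto $\cP_t$. Let $\nabla^*$ be the adjoint of $\nabla$, so that $\nabla^*A=z\cdot A-\operatorname{div}A$. The operator $N=\nabla^*\nabla$ multiplies the Hermite component of level $j$ by $j$. The Ornstein--Uhlenbeck semigroup is $U_\tau=e^{-\tau N}$. With $\rho=e^{-\tau}$ and $\sigma=\sqrt{1-\rho^2}$, it is given by $U_\tau f(z)=\E_{\xi\sim\gamma}f(\rho z+\sigma\xi)$. We have
\[
\nabla U_\tau=\rho\,U_\tau\nabla,\qquad \Var f\le\E|\nabla f|^2=\E[fNf],\qquad \E(Nf)^2=\E|\nabla f|^2+\E|\nabla^2f|^2 ,
\]
and $\E|\nabla^jb|^2\le T^j\,\E b^2$ for $b\in\cP_T$. For a constant symmetric $j$-tensor $A$, write $\ip{A,H_j}=(\nabla^*)^jA$. Every $g\in\cP_t$ has an expansion $g=\sum_{j\le t}\ip{g_j,H_j}/\sqrt{j!}$ with $\E g^2=\sum_j|g_j|^2$.

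\subsection{Pseudo-distributions}
A degree-four pseudo-distribution is a linear functional $\pE$ on polynomials of degree at most four in some indeterminates, with $\pE1=1$ and $\pE a^2\ge0$ whenever $\deg a\le2$. It satisfies a constraint $c=0$ if $\pE[cb]=0$ whenever $\deg(cb)\le4$. Every point that satisfies the constraints gives a pseudo-distribution. All pseudo-distributions in this paper have degree four.

One can optimize over pseudo-distributions by a semidefinite program of polynomial size~\cite{FKP19}. We use the real RAM model and treat such programs, and eigenvalue problems, as solved exactly. All of our programs are explicitly bounded.

\subsection{Sum-of-squares proofs}
We use the following rules, often without comment.

\begin{fact}\label{fact:sos}
\begin{enumerate}
\item If $\mathsf Q$ is a positive semidefinite quadratic form and the entries of $a$ have degree at most two, then $\pE\,\mathsf Q(a)\ge0$.
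\item The product of two nonnegative polynomials of degree at most two has nonnegative pseudo-expectation. Under $w_i^2=w_i$, either factor may first be rewritten using $w_i=w_i^2$ and $1-w_i=(1-w_i)^2$.
\item If the entries of $a$ and $b$ have degree at most one, then $\pE\ip{a,b}^2\le\pE\,|a|^2|b|^2$.
\item If the entries of $a$ and $b$ have degree at most two, then $\pE\ip{a,b}\le(\pE|a|^2)^{1/2}(\pE|b|^2)^{1/2}$.
\end{enumerate}
\end{fact}

The first two rules hold because a nonnegative quadratic is a sum of squares. The third is Lagrange's identity, and the fourth is the Cauchy--Schwarz inequality for a positive semidefinite bilinear form.

\section{List-Decoding Moments of Generative Models}\label{sec:list}

In this section we produce a list of constant size that contains a good estimate of one component. In this section and the next, $q$ ranges over $\cP_p$, and the constants in $O(\cdot)$ depend only on $p$ and $r$, except in the running time $n^{O(1)}$. We fix quantities
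\[
H=(2\kappa)^{O(1)},\qquad L(\theta)=(\kappa/\theta)^{O(1)},
\]
both at least $1$, as provided by Lemma~\ref{lem:regular} and Theorem~\ref{thm:remez}.

\begin{definition}[Good Set]\label{def:good}
A set $I\subseteq[n]$ is \emph{$\theta_0$-good} for $P$ if the following hold, where $\norm q=\norm q_P$.
\begin{enumerate}
\item[(G1)] $|q|_I^2\le2\norm q^2$ for all $q$.
\item[(G2)] $\pE\,\frac1n\sum_{i\in I}q(y_i)^4\le H\,\pE\norm q^4$ for every pseudo-distribution over $q$.
\item[(G3)] For every $\theta\in[\theta_0,1/2]$ and every pseudo-distribution over $(w,q)$ satisfying $w_i^2=w_i$,
\[
\frac1n\sum_{i\in I}\pE\big[w_i\norm q^2\big]\le\theta\,\pE\norm q^2+L(\theta)\,\frac1n\sum_{i\in I}\pE\big[w_iq(y_i)^2\big].
\]
\end{enumerate}
\end{definition}

\begin{lemma}[Typical samples are good]\label{lem:good}
Let $X$ consist of $n\ge(m+d)^{(\kappa/\theta_0)^{O(1)}}$ independent draws from an $(r,\kappa)$-generative model $P$ with latent dimension at most $m$. With probability at least $1-2n^{-1/4}$, one can delete at most $n^{3/4}$ draws so that every subset of the remaining draws is $\theta_0$-good for $P$.
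\end{lemma}

We prove this in Appendix~\ref{app:good}, using Sections~\ref{sec:anti}--\ref{sec:toolkit}. It contains Theorem~\ref{thm:cert}.

For $\beta\in(0,1/4]$, set
\[
B=\frac4\beta L(\beta/4),\quad K=\frac{100HB^2}{\beta},\quad\theta_1=\frac{\beta^3}{1024KB},\quad\delta=\frac{\beta^3}{1024K\,L(\theta_1)},\quad\Lambda^2=\max\{B,2/\delta\}.
\]
Each of these quantities and its reciprocal is at most $(\kappa/\beta)^{O(1)}$.

\begin{theorem}[A List of Constant Size]\label{thm:long}
Let $I$ be $\theta_1$-good for $P$, with $|I|\ge\beta n$ and $n\ge(d+1)^{(\kappa/\beta)^{O(1)}}$. In time $n^{O(1)}$ one can compute a list of $\exp((\kappa/\beta)^{O(1)})$ nonempty subsets of $[n]$. With probability at least $1-\beta/1000$, the list contains a set $S$ with
\begin{equation}\label{eq:accurate}
\Lambda^{-1}\norm q\le|q|_S\le\Lambda\norm q\qquad\text{for all }q\in\cP_p .
\end{equation}
\end{theorem}

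\subsection{Algorithm}
For $S\subseteq[n]$, let $V_S$ be a linear complement in $\cP_p$ of the polynomials that vanish on $S$. Then $|\cdot|_S$ is a norm on $V_S$. The indeterminate $q$ ranges over $V_S$. Let $n_0=\lceil\beta n/2\rceil$. Our constraint system is
\[
\mathcal A_S=\left\{\begin{aligned}
&w_i^2=w_i\ \ (i\in S),\qquad w_i=0\ \ (i\notin S),\qquad |q|_S^2=1,\\
&\textstyle\sum_i\pE w_i=n_0,\qquad \frac1n\sum_i\pE\big[w_iq(y_i)^2\big]\le\delta
\end{aligned}\right\}.
\]
The second line consists of linear conditions on $\pE$.

\begin{mdframed}
\begin{algorithm}[Trim and Cut]\label{alg:list}\mbox{}
\begin{description}
\item[Given:] Points $y_1,\dots,y_n$.
\item[Output:] A list of subsets of $[n]$.
\item[Operation:] Set $S=[n]$ and repeat the following.
\begin{enumerate}
\item \textbf{Trim.} While some pseudo-distribution satisfying $|q|_S^2=1$ has $\frac1n\sum_{i\in S}\pE q(y_i)^4>K$, delete one index $i\in S$, chosen with probability proportional to $\pE q(y_i)^4$.
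\item \textbf{Record.} If $S$ is empty, stop. Otherwise add $S$ to the list.
\item \textbf{Solve.} Find a pseudo-distribution satisfying $\mathcal A_S$ that minimizes $|\pE w|^2$. If there is none, stop.
\item \textbf{Cut.} Choose $i$ with probability $\pE w_i/n_0$. Set $g(y)=\pE[w_iq(y)^2]/\pE w_i$, and delete every $l\in S$ with $g(y_l)\ge1/2$.
\end{enumerate}
\end{description}
\end{algorithm}
\end{mdframed}

\paragraph{Analysis of the Algorithm.}
Call $S$ \emph{healthy} if $|S\cap I|\ge\beta n/2$. Call it \emph{tight} if $|q|_S^2\le(2/\delta)\norm q^2$ for all $q\in\cP_p$. For healthy $S$, apply (G3) to the point $(\mathbf 1_{S\cap I},q)$ with $\theta=\beta/4$. This gives
\begin{equation}\label{eq:healthy}
\norm q^2\le B|q|_S^2\qquad\text{for all }q\in\cP_p .
\end{equation}
So a set that is both healthy and tight satisfies~\eqref{eq:accurate}.

\begin{lemma}[Trimming Rarely Deletes Inliers]\label{lem:trim}
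A trimming step at a healthy $S$ deletes an element of $I$ with probability at most $\beta/100$.
\end{lemma}
\begin{proof}
The quadratics $B|q|_S^2\pm\norm q^2$ are nonnegative by~\eqref{eq:healthy}, so $\pE\norm q^4\le B^2$. By (G2), the indices in $I$ carry total weight at most $HB^2n$. The total weight on $S$ exceeds $Kn$.
\end{proof}

\begin{lemma}[Every Cut Makes Progress]\label{lem:progress}
Each cut deletes at least $n/(4K)$ indices. In particular, a run makes at most $4K$ cuts.
\end{lemma}
\begin{proof}
The matrix $\pE[w_iqq^\top]/\pE w_i$ is positive semidefinite. It has trace one in a basis of $V_S$ that is orthonormal for $|\cdot|_S$. So $g=\sum_b\lambda_bq_b^2$ is a convex combination with $|q_b|_S=1$, and $\frac1n\sum_{l\in S}g(y_l)=1$. Trimming has finished, so $\frac1n\sum_{l\in S}q_b(y_l)^4\le K$ for each $b$. By convexity, $\frac1n\sum_{l\in S}g(y_l)^2\le K$.

The indices with $g(y_l)<1/2$ contribute at most $1/2$ to $\frac1n\sum_{l\in S}g(y_l)$. If $\phi n$ indices are deleted, then Cauchy--Schwarz gives $1/2\le\sqrt{\phi K}$.
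\end{proof}

\begin{lemma}[Cuts Often Spare the Inliers]\label{lem:cut}
Suppose a recorded set $S$ is healthy but not tight. Then $\mathcal A_S$ is feasible. With probability at least $\beta/4$, the next cut deletes at most $\beta n/(16K)$ elements of $I$.
\end{lemma}
\begin{proof}
There is a $q_*$ with $|q_*|_S=1$ and $\norm{q_*}^2\le\delta/2$. By~\eqref{eq:healthy}, polynomials that vanish on $S$ have $\norm q=0$, so we may take $q_*\in V_S$. Choose $J\subseteq S\cap I$ of size $n_0$. By (G1), the point $(\mathbf 1_J,q_*)$ satisfies $\mathcal A_S$.

Let $a=\pE w$ for the pseudo-distribution found in Step 3. The vector $a$ has minimum norm in a convex set that contains $\mathbf 1_J$, so $\ip{a,\mathbf 1_J}\ge|a|^2\ge n_0^2/n$. The chosen index $i$ therefore lies in $I$ with probability at least $n_0/n\ge\beta/2$.

By (G3) and~\eqref{eq:healthy},
\[
\frac1n\sum_{i\in I}\pE\big[w_i\norm q^2\big]\le\theta_1B+L(\theta_1)\delta=\frac{\beta^3}{512K}=:\zeta .
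\]
Let $e_i=\pE[w_i\norm q^2]/a_i\ge0$. Over the choice of $i$, the mean of $e_i\mathbf 1_{i\in I}$ is at most $\zeta n/n_0\le2\zeta/\beta$. By Markov's inequality, with probability at least $\beta/2-\beta/4$ we have both $i\in I$ and $e_i\le8\zeta/\beta^2$. In that case (G1) gives $\frac1n\sum_{l\in I}g(y_l)\le2e_i\le16\zeta/\beta^2$. So at most $32\zeta n/\beta^2=\beta n/(16K)$ elements of $I$ are deleted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Consider one run. It makes at most $n$ trimming steps. By Lemma~\ref{lem:trim}, the number of elements of $I$ deleted by trimming steps at healthy sets is stochastically dominated by $\mathrm{Bin}(n,\beta/100)$. It exceeds $\beta n/4$ with probability at most $e^{-\beta n/2}$.

By Lemmas~\ref{lem:progress} and~\ref{lem:cut}, with probability at least $(\beta/4)^{4K}$, every cut at a healthy set that is not tight deletes at most $\beta n/(16K)$ elements of $I$. These cuts then delete at most $\beta n/4$ elements of $I$ in total.

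Both favorable events hold with probability at least $\frac12(\beta/4)^{4K}$, by the lower bound on $n$. When they do, $S$ stays healthy until a tight set is recorded. The run cannot stop earlier, by Lemma~\ref{lem:cut}. So it records a set that is healthy and tight.

We repeat the run $\lceil2(4/\beta)^{4K}\ln(1000/\beta)\rceil$ times and merge the lists. The number of runs, the number $K$ and the dimension of $\cP_p$ are all at most $n$. So we solve $n^{O(1)}$ degree-four programs, each in at most $2n$ indeterminates.
\end{proof}

\section{Outlier-Robust Clustering of Generative Models}\label{sec:cluster}

We now prove Theorems~\ref{thm:main} and~\ref{thm:list} and Corollary~\ref{cor:tv}. Set
\[
\beta=\alpha/2,\qquad\theta=\alpha^3\eta/100,\qquad\Gamma=\sqrt{L(\theta)/\theta},\qquad\Delta=\Lambda^4\Gamma^{22}=\lambda^{O(1)} .
\]
Apply Lemma~\ref{lem:good} to each $X_j$, with $\theta_0=\min\{\theta,\theta_1\}$. We obtain $\theta_0$-good sets $I_j'\subseteq I_j$ with $|I_j\setminus I_j'|\le n^{3/4}\le\alpha\eta n/10$. Let $\cL$ be the list from Theorem~\ref{thm:long}. For each $j$, it contains a set $S_j$ that satisfies~\eqref{eq:accurate} for $P_j$. Since $k\le1/\alpha$, all of this holds with probability at least $0.995$, and we condition on it. Write $\norm q_j=\norm q_{P_j}$.

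For each ordered pair $S,S'\in\cL$, compute a polynomial $q_{S,S'}$ that maximizes $|q|_S/|q|_{S'}$ subject to $|q|_S>0$. The value $+\infty$ is allowed. This is a generalized eigenvalue problem. Let $\cQ$ be the set of these polynomials.

\subsection{Algorithm}
For $q\in\cQ$ and $l,l'\in[n]$, define
\[
\dist_q(l,l')=\frac{\big|\ln|q(y_l)|-\ln|q(y_{l'})|\big|}{\ln\Gamma}.
\]
We take this to be $0$ if both values of $q$ vanish and $\infty$ if exactly one does. It satisfies the triangle inequality.

\begin{mdframed}
\begin{algorithm}[Clustering Nonlinear Mixtures]\label{alg:cluster}\mbox{}
\begin{description}
\item[Given:] Points $y_1,\dots,y_n$ and the set $\cQ$.
\item[Output:] A family of subsets of $[n]$, and a partition of $[n]$.
\item[Operation:]\mbox{}
\begin{enumerate}
\item Set $\cQ'=\emptyset$, and let $\dist=\max_{q\in\cQ'}\dist_q$, initially $0$. Call an ordered pair of indices \emph{far} if its distance exceeds $20$.
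\item While adding some $q\in\cQ$ to $\cQ'$ would create at least $\alpha^2n^2/4$ new far pairs, add it.
\item Call an index \emph{heavy} if at least $\alpha n/2$ indices lie within distance $2$ of it. Choose a maximal set of heavy indices at pairwise distance more than $6$, and call them \emph{centers}.
\item Output the balls of radius $8$ around the centers. Also output the partition that assigns each index to a nearest center.
\end{enumerate}
\end{description}
\end{algorithm}
\end{mdframed}

\paragraph{Analysis of the Algorithm.}
Call $l\in I_j'$ \emph{typical for $q$} if $\Gamma^{-1}\norm q_j\le|q(y_l)|\le\Gamma\norm q_j$.

\begin{lemma}[Each Polynomial Has One Scale on Each Cluster]\label{lem:typical}
For every $q\in\cP_p$, all but at most $4\theta n$ indices of $I_j'$ are typical for $q$.
\end{lemma}
\begin{proof}
If $\norm q_j=0$, then every index is typical by (G1). Otherwise, by (G1), at most $2n/\Gamma^2\le2\theta n$ indices violate the upper bound. Let $J$ be the set of indices that violate the lower bound. Applying (G3) to the point $(\mathbf 1_J,q)$ gives $|J|/n\le\theta+L(\theta)/\Gamma^2=2\theta$.
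\end{proof}

Define the \emph{core} $I_j^\circ$ to be the set of indices in $I_j'$ that are typical for every $q\in\cQ'$.

\begin{lemma}[Cores Are Large, Narrow and Far Apart]\label{lem:core}
Each core has diameter at most $2$, and $|I_j\setminus I_j^\circ|\le0.3\,\alpha\eta n$. If $P_i$ and $P_j$ are $(p,\Delta)$-separated, then every index of $I_i^\circ$ is at distance more than $16$ from every index of $I_j^\circ$.
\end{lemma}
\begin{proof}
The diameter bound follows from the definition of typical. Step 2 ends with $|\cQ'|\le4/\alpha^2$. By Lemma~\ref{lem:typical}, $|I_j\setminus I_j^\circ|\le0.1\,\alpha\eta n+16\theta n/\alpha^2=0.26\,\alpha\eta n$.

Suppose that $\norm q_i>\Delta\norm q_j$ for some $q$. By~\eqref{eq:accurate}, $|q|_{S_i}>\Delta\Lambda^{-2}|q|_{S_j}$. The maximizer $q_*=q_{S_i,S_j}$ satisfies the same inequality. Using~\eqref{eq:accurate} again, we get $\norm{q_*}_i>\Gamma^{22}\norm{q_*}_j$.

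Let $A_i\subseteq I_i^\circ$ and $A_j\subseteq I_j^\circ$ consist of the indices that are also typical for $q_*$. Each has size at least $0.8\,\alpha n$, and every pair in $A_i\times A_j$ has $\dist_{q_*}>20$. There are more than $\alpha^2n^2/4$ such pairs and Step 2 has ended, so at least one of them is far. The triangle inequality now shows that the two cores are at distance more than $20-2-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eta\le\alpha/2$, since replacing $\eta$ by $\alpha\eta$ changes only $C$. The running time is $n^{O(1)}$ because $|\cQ|\le|\cL|^2\le n^{O(1)}$.

The balls of radius $2$ around the centers are disjoint, so there are at most $2/\alpha$ centers. Every index of a core is heavy, and so lies within distance $6$ of a center. The whole core then lies in the ball of radius $8$ around that center, which proves the first claim. Such a ball has diameter at most $16$, so it cannot meet the cores of two separated components. This proves the second claim.

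Now assume that all pairs are separated and that at most $\alpha n/4$ indices lie outside $\bigcup_jI_j$. At most $\alpha n/4+0.3\,\eta n<\alpha n/2$ indices lie outside the cores. So every center is within distance $2$ of some core, and this core is unique by Lemma~\ref{lem:core}. Two centers cannot share a core, since they would be within distance $6$ of each other.

Every core is within distance $6$ of some center. It is then within distance $8$ of that center's own core, so the two cores coincide. Thus centers and cores are in bijection. An index of a core is within distance $4$ of its own center and more than $14$ from every other center. So the partition places all core indices correctly.
\end{proof}

\subsection{Shortening the List}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Use the setup above with $k=1$ and $\eta=1/2$. Say that an index $l$ \emph{fits} $(S,q)$ if $(\Gamma\Lambda)^{-1}|q|_S\le|q(y_l)|\le\Gamma\Lambda|q|_S$. For each $S\in\cL$, use linear programming to look for a vector $u^S\in[0,1]^n$ with
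\[
\sum_lu^S_l\ge0.9\,\alpha n,\qquad\sum_{l\text{ does not fit }(S,q)}u^S_l\le4\theta n\quad\text{for all }q\in\cQ .
\]
Discard $S$ if there is none. The set $S_1$ survives, because $\mathbf 1_{I_1'}$ is feasible by Lemma~\ref{lem:typical}. Output a maximal family of surviving sets in which $\ip{u^S,u^{S'}}\le8\theta n$ for all distinct members $S,S'$.

If $S_1$ is not in the family, then $\ip{u^{S_1},u^{S}}>8\theta n$ for some member $S$. For each $q\in\cQ$, some index then fits both $(S_1,q)$ and $(S,q)$. Apply this to $q_{S_1,S}$ and $q_{S,S_1}$. It follows that $|\cdot|_S$ and $|\cdot|_{S_1}$ agree to within a factor $(\Gamma\Lambda)^2$ on all of $\cP_p$. In either case some member has the required accuracy.

It remains to bound the size of the family. Numbers $u_1,\dots,u_t\in[0,1]$ satisfy $\sum_au_a-\sum_{a<b}u_au_b\le1$, by the Bonferroni inequality for independent events. Averaging this over $l\in[n]$, any $t$ members satisfy $0.9\,\alpha t-4\theta t^2\le1$. This fails for $t=\lfloor2/\alpha\rfloor+1\le3/\alpha$.
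\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tv}]
Generate the sample by drawing the labels and then taking points from the sets $X_j$. By the Chernoff bound, with probability at least $0.999$ each component receives at least $0.9\,\alpha n$ points. After the corruption we have a $(0.8\,\alpha)$-contaminated sample with at most $\alpha n/10$ outliers. By Proposition~\ref{prop:tv}, all pairs of components are $(2r^3,\Delta)$-separated if $C$ is large enough. Apply the last part of Theorem~\ref{thm:main}, whose proof fails with probability at most $0.005$.
\end{proof}

\section{Anti-Concentration in Degree Four}\label{sec:anti}

This section contains our main technical result. Fix an integer $s\ge0$ and a $\kappa$-regular map $\Psi$. Let $Z=\Psi(z)$ with $z\sim\gamma$. For a polynomial $g$ on $\R^\ell$, write $\norm g^2=\E g(Z)^2$. Define a space of functions on $\R^m$ by
\[
\cS_T=\operatorname{span}\big(\cP_T\ \cup\ \{g\circ\Psi:\deg g\le2s\}\ \cup\ \{\partial_a(g\circ\Psi):\deg g\le s,\ a\le m\}\big).
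\]
Points $z_i\in\R^m$, indexed by a set $I\subseteq[n]$, are \emph{$T$-dominated} if
\begin{equation}\label{eq:dom}
\frac1n\sum_{i\in I}b(z_i)^2\le2\,\E_\gamma b^2\qquad\text{for all }b\in\cS_T .
\end{equation}

Fix a pseudo-distribution over $(w_i)_{i\in I}$ and further indeterminates $u$, satisfying $w_i^2=w_i$. A \emph{linear family} is a function $\sum_au_af_a$, where the $f_a$ are fixed functions. Define
\[
\nu(f)=\frac1n\sum_{i\in I}w_if(z_i).
\]
For a function $g$ on $\R^\ell$ we abbreviate $\nu(g\circ\Psi)$ to $\nu(g)$. By~\eqref{eq:dom} and Fact~\ref{fact:sos}, every linear family $f$ in $\cS_T$ satisfies
\begin{equation}\label{eq:nudom}
\pE\,\nu(f^2)\le2\,\pE\,\E f^2 .
\end{equation}

\begin{theorem}[Small on a Large Subset Implies Small Everywhere]\label{thm:remez}
There is a constant $C_s$ with the following property. Let $\theta\in(0,1/2]$ and $L=(\kappa/\theta)^{C_s}$, and suppose the points are $T$-dominated for some $T\ge L$. Then every linear family $g$ of polynomials of degree at most $s$ satisfies
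\[
\pE\big[\nu(1)\norm g^2\big]\le\theta\,\pE\norm g^2+L\,\pE\,\nu(g^2).
\]
\end{theorem}

Let $a$ and $b$ be scalar or tensor valued functions of Gaussian variables, with coefficients of degree at most two in the indeterminates. Define
\[
\tip{a,b}=\pE\,\E\ip{a,b},\qquad\tn a=\tip{a,a}^{1/2}.
\]
This form is positive semidefinite, so the Cauchy--Schwarz and triangle inequalities hold for it. Every function that appears inside $\tn\cdot$ below has degree at most one in $w$ and at most one in $u$.

\subsection{A Polynomial Proxy for the Subset}

Let $W\in\cP_T$ be the polynomial with $\E[Wb]=\nu(b)$ for all $b\in\cP_T$. Its coefficients are linear in $w$. For every real vector $w$, Cauchy--Schwarz and~\eqref{eq:dom} give
\[
\E W^2=\nu(W)\le\Big(\frac1n\sum_iw_i^2\Big)^{1/2}(2\,\E W^2)^{1/2}.
\]
So $\E W^2\le\frac2n\sum_iw_i^2$. Hence, modulo the constraints $w_i^2=w_i$, the polynomial $2-\E W^2$ is a nonnegative quadratic.

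Fix $\tau\in(0,1]$, and put $\rho=e^{-\tau}$ and $\sigma=\sqrt{1-\rho^2}$. Let $z,\xi\sim\gamma$ be independent, and set
\[
x=\rho z+\sigma\xi,\qquad\xi'=\sigma z-\rho\xi .
\]
Then $x$ and $\xi'$ are also independent standard Gaussians. For a polynomial $R(z,\xi)$, define
\[
\cE[R](z)=\E_\xi\big[W(x)R(z,\xi)\big],\qquad\bar\nu(R)=\frac1n\sum_{i\in I}w_i\,\E[R\mid x=z_i].
\]
If $\deg R\le T$, then $\E[R\mid x]\in\cP_T$, and so $\bar\nu(R)=\E[W(x)R]$. Also, for fixed $\xi'$, such an $R$ is a polynomial in $x$ of degree at most $T$. Applying~\eqref{eq:dom} and averaging over $\xi'$, we obtain
\begin{equation}\label{eq:dom2}
\frac1n\sum_{i\in I}\pE\,\E[R^2\mid x=z_i]\le2\tn R^2
\end{equation}
whenever the coefficients of $R$ have degree at most two. In particular, $\pE\,\bar\nu(R^2)\le2\tn R^2$ for a linear family $R$.

If $W$ took values in $[0,1]$, then $\cE$ would be a contraction. The next lemma says that this is nearly true.

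\begin{lemma}[The Proxy Acts Like a Bounded Function]\label{lem:proxy}
There is an absolute constant $C_0$ with the following property. Let $t\ge1$ and $T\ge(C_0t/\tau)^2$. Then every linear family $R(z,\xi)$ of polynomials of degree at most $t$ satisfies
\[
\tn{\cE[R]}^2\le2\,\pE\,\bar\nu(R^2)+\tau^2\tn R^2\le5\tn R^2 .
\]
\end{lemma}
\begin{proof}
We bound the two orthogonal parts $\Pi_{T-t}\cE[R]$ and $(1-\Pi_{T-t})\cE[R]$ separately.

\textbf{Low levels.} Let $b=\Pi_{T-t}\cE[R]$. The product $R\cdot b(z)$ has degree at most $T$. Therefore
\[
\tn b^2=\pE\,\E[W(x)\,R\,b(z)]=\frac1n\sum_{i\in I}\pE\,\E\big[(w_iR)\cdot b(z)\mid x=z_i\big]\le\big(\pE\,\bar\nu(R^2)\big)^{1/2}\cdot\sqrt2\,\tn b ,
\]
by Fact~\ref{fact:sos}(4) and~\eqref{eq:dom2}. So $\tn b^2\le2\,\pE\,\bar\nu(R^2)$.

\textbf{High levels.} Let $V=W-\Pi_{T-2t}W$. The contribution of $\Pi_{T-2t}W$ to $\cE[R]$ has degree at most $T-t$. So it suffices to bound the seminorm of $\E_\xi[V(x)R]$. Expand $R=\sum_{j\le t}\ip{R_j(z),H_j(\xi)}/\sqrt{j!}$, so that $\sum_j\tn{R_j}^2=\tn R^2$. Integration by parts in $\xi$ gives
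\[
\E_\xi[V(x)R]=\sum_{j\le t}\frac{\sigma^j}{\sqrt{j!}}\ip{R_j,U_\tau\nabla^jV}.
\]
All Hermite levels of $\nabla^jV$ exceed $T-3t$. Hence $\E|U_\tau\nabla^jV|^2\le T^te^{-2\tau(T-3t)}\,\E W^2$, as quadratic forms in $w$. Now apply Fact~\ref{fact:sos}(3), then Lemma~\ref{lem:product} to each pair of coordinates, and then $\E W^2\le2$:
\[
\tn{\ip{R_j,U_\tau\nabla^jV}}^2\le\tn{R_j\otimes U_\tau\nabla^jV}^2\le4(8T)^t\cdot2T^te^{-2\tau(T-3t)}\,\tn{R_j}^2 .
\]
Summing over $j$, we get
\[
\tn{\E_\xi[V(x)R]}^2\le8(t+1)(8T^2)^te^{-2\tau(T-3t)}\tn R^2 .
\]
We have $2\tau(T-3t)\ge\tau T\ge C_0t\sqrt T$. The logarithm of $8(t+1)(8T^2)^t\tau^{-2}$ is $O(t\ln T)$. So the last bound is at most $\tau^2\tn R^2$ if $C_0$ is large enough.
\end{proof}

The lemma extends to tensor-valued $R$ by summing over coordinates.

\subsection{Small Values Imply Small Gradients}

\begin{lemma}[Gradient Bound for Polynomials]\label{lem:gradient}
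There is an absolute constant $c\ge1$ with the following property. Let $\theta\in(0,1/2]$, $t\ge1$ and $T\ge(t/\theta)^c$, and suppose the points are $T$-dominated. Then every linear family $f$ in $\cP_t$ satisfies
\[
\pE\,\nu(|\nabla f|^2)\le\theta\big(\tn f^2+\tn{Nf}^2\big)+\theta^{-c}\,\pE\,\nu(f^2).
\]
\end{lemma}
\begin{proof}
In this proof $O(\cdot)$ hides absolute constants. If $\tn f^2+\tn{Nf}^2=0$, the claim follows from~\eqref{eq:nudom}. Otherwise, scale $f$ so that this sum is $1$. Put $A=\nabla f$ and $\varepsilon^2=\pE\,\nu(f^2)$. Then $\tn A\le1$ and $\tn{\nabla A}\le1$.

Let $\tau_1=\theta^2$ and $\tau_0=\theta^{146}$. For $c$ large enough, Lemma~\ref{lem:proxy} applies to every $\tau\in[\tau_0,\tau_1]$. For such $\tau$, define
\[
h=U_\tau W,\qquad\Phi(\tau)=\tn{hA}^2,\qquad D=\tn{\nabla h\otimes A}.
\]
If $R$ depends only on $z$, then $\cE[R]=hR$. So Lemma~\ref{lem:proxy} gives
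\begin{equation}\label{eq:bounded}
\Phi(\tau)\le5,\qquad\tn{h\nabla A}^2\le5,\qquad\tn{hNf}^2\le5 .
\end{equation}
By Fact~\ref{fact:sos}(3), we also have $\tn{A\cdot\nabla h}\le D$.

\textbf{Step 1: $fh$ is small.} Write $f(x)=f(z)+\sigma A(z)\cdot\xi+R$. Lemma~\ref{lem:taylor} gives $\tn R^2\le5\tau^2$. Integration by parts gives $\cE[A\cdot\xi]=\sigma A\cdot U_\tau\nabla W=\sigma e^\tau A\cdot\nabla h$. Therefore
\[
fh=\cE[f(x)]-\sigma^2e^\tau A\cdot\nabla h-\cE[R].
\]
Since $\bar\nu(f(x)^2)=\nu(f^2)$, Lemma~\ref{lem:proxy} bounds the seminorm of the first term by $\sqrt2\,\varepsilon+\tau$. It bounds that of the last term by $5\tau$. Also $\sigma^2e^\tau=e^\tau-e^{-\tau}\le3\tau$. Hence
\begin{equation}\label{eq:fh}
\tn{fh}\le6\big(\varepsilon+\tau(1+D)\big).
\end{equation}

\textbf{Step 2: integration by parts.} We have $\nabla^*(h^2A)=h^2Nf-2h\,A\cdot\nabla h$. So, by~\eqref{eq:bounded},
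\[
\Phi=\pE\,\E\big[f\,\nabla^*(h^2A)\big]=\tip{fh,\ hNf-2A\cdot\nabla h}\le3(1+D)\tn{fh}.
\]
Combine this with~\eqref{eq:fh} and with $\varepsilon(1+D)\le\varepsilon^2/(4\tau)+\tau(1+D)^2$. We obtain
\begin{equation}\label{eq:phi}
\Phi\le72\,\tau(1+D^2)+5\varepsilon^2/\tau .
\end{equation}

\textbf{Step 3: a differential inequality.} Since $\partial_\tau h=-Nh$,
\[
-\Phi'=2\,\pE\,\E\big[\nabla h\cdot\nabla(h|A|^2)\big]=2D^2+4\tip{\nabla h\otimes A,\ h\nabla A}\ge2D^2-4\sqrt5\,D\ge D^2-20 .
\]
Substituting into~\eqref{eq:phi} shows that, throughout $[\tau_0,\tau_1]$,
\[
\Phi+72\,\tau\Phi'\le O(\tau_1+\varepsilon^2/\tau_0).
\]
The left side equals $72\,\tau^{71/72}(\tau^{1/72}\Phi)'$. Integrate from $\tau_0$ to $\tau_1$ and use $\Phi(\tau_0)\le5$. This gives
\begin{equation}\label{eq:decay}
\Phi(\tau_1)\le5(\tau_0/\tau_1)^{1/72}+O(\tau_1+\varepsilon^2/\tau_0)=O(\theta^2+\theta^{-146}\varepsilon^2).
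\end{equation}

\textbf{Step 4: removing the smoothing.} Take $\tau=\tau_1$. Then
\[
\pE\,\nu(|A|^2)=\pE\,\bar\nu(|A(x)|^2)\le2\,\pE\,\bar\nu(|A(z)|^2)+2\,\pE\,\bar\nu(|A(x)-A(z)|^2).
\]
Since $2t\le T$, we have $\bar\nu(|A(z)|^2)=\E[h|A|^2]$. So the first term on the right equals $2\tip{hA,A}\le2\sqrt{\Phi(\tau_1)}$. By~\eqref{eq:dom2}, the second term is at most
\[
4\tn{A(x)-A(z)}^2=8\tip{A,(1-U_{\tau_1})A}\le8\tau_1\tn{\nabla A}^2\le8\theta^2 .
\]
Together with~\eqref{eq:decay}, this gives
\[
\pE\,\nu(|A|^2)\le O(\theta+\theta^{-73}\varepsilon)\le O(\theta+\theta^{-147}\varepsilon^2).
\]
Finally, replace $\theta$ by a small constant multiple of itself and enlarge $c$.
\end{proof}

The degree $t$ enters only through the requirement on $T$. This lets us pass to the non-polynomial functions $g\circ\Psi$ by truncation.

\begin{lemma}[Gradient Bound for Regular Distributions]\label{lem:gradient2}
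Let $\theta\in(0,1/2]$. For a suitable $L=(\kappa/\theta)^{O_s(1)}$, if the points are $T$-dominated with $T\ge L$, then every linear family $g$ of polynomials of degree at most $s$ satisfies
\[
\pE\,\nu(|\nabla g|^2)\le\theta\,\pE\norm g^2+L\,\pE\,\nu(g^2).
\]
\end{lemma}
\begin{proof}
Let $f=g\circ\Psi$ and $M=\tn f^2+\tn{Nf}^2$. By Lemma~\ref{lem:regular}, $M\le2K_0\,\pE\norm g^2$ and $\pE\,\nu(|\nabla g|^2)\le\kappa^2\,\pE\,\nu(|\nabla f|^2)$. Put $\vartheta=\theta/(28\kappa^2K_0)$, $t=\lceil\vartheta^{-c}\rceil$ and $\bar f=\Pi_tf$. We take $L\ge(t/\vartheta)^c$.

The function $f-\bar f$ and its partial derivatives lie in $\cS_T$. The Hermite expansion gives $\tn{f-\bar f}^2\le M/t^2$ and $\tn{\nabla(f-\bar f)}^2\le M/t$. Apply~\eqref{eq:nudom} to these differences and Lemma~\ref{lem:gradient} to $\bar f$:
\begin{align*}
\pE\,\nu(|\nabla f|^2)&\le2\,\pE\,\nu(|\nabla\bar f|^2)+4M/t\\
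&\le2\vartheta M+2\vartheta^{-c}\big(2\,\pE\,\nu(f^2)+4M/t^2\big)+4M/t\\
&\le14\,\vartheta M+4\vartheta^{-c}\,\pE\,\nu(f^2).
\end{align*}
Multiplying by $\kappa^2$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:remez}}

\begin{proof}
We use induction on the degree of $g$. If $g$ has degree zero, then $\nu(1)\norm g^2=\nu(g^2)$. For the inductive step, write
\[
\omega=\nu(1),\qquad\mu=\E g(Z),\qquad v=\Var g(Z),\qquad b_1=\E|\nabla g(Z)|^2 .
\]

We first bound $\omega^2\norm g^2=(\omega\mu)^2+\omega^2v$. The following inequalities hold after applying $\pE$.
\begin{itemize}
\item $\nu(g)^2\le\nu(g^2)$, by Fact~\ref{fact:sos}(1) applied to the entries $w_i\,g(\Psi(z_i))$.
\item $\nu(g-\mu)^2\le2\omega v$, by Fact~\ref{fact:sos}(3) and~\eqref{eq:dom}.
\item $\omega^2v\le\omega v$. Indeed, put $w_i=0$ for $i\notin I$. Then $\omega-\omega^2=\frac1{2n^2}\sum_{i,l\le n}(w_i-w_l)^2$ modulo the constraints.
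\item $\omega v\le\kappa^2\omega b_1$, by Lemma~\ref{lem:regular}(a).
\end{itemize}
Since $\omega\mu=\nu(g)-\nu(g-\mu)$, these give
\[
\pE\big[\omega^2\norm g^2\big]\le2\,\pE\,\nu(g^2)+5\kappa^2\,\pE[\omega b_1].
\]
We also have $\pE[(\omega-\theta)^2\norm g^2]\ge0$. Therefore
\begin{equation}\label{eq:descend}
\pE\big[\omega\norm g^2\big]\le\frac\theta2\,\pE\norm g^2+\frac1\theta\,\pE\,\nu(g^2)+\frac{5\kappa^2}{2\theta}\,\pE[\omega b_1].
\end{equation}

Apply the induction hypothesis to each partial derivative of $g$, with parameter $\theta'=\theta^2/(10\kappa^2K_0)$, and let $L'$ be the resulting coefficient. Then apply Lemma~\ref{lem:gradient2} with parameter $\theta''=\theta^2/(10\kappa^2L')$, and let $L''$ be the resulting coefficient. Since $b_1\le K_0\norm g^2$ by Lemma~\ref{lem:regular}(b),
\[
\pE[\omega b_1]\le\theta'K_0\,\pE\norm g^2+L'\,\pE\,\nu(|\nabla g|^2)\le\frac{\theta^2}{5\kappa^2}\,\pE\norm g^2+L'L''\,\pE\,\nu(g^2).
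\]
Substitute this into~\eqref{eq:descend}. Both $L'$ and $L''$ are $(\kappa/\theta)^{O_s(1)}$, so the theorem follows.
\end{proof}

\section{Regular Distributions}\label{sec:regular}

\paragraph{Examples.}
A linear map onto $\R^\ell$ whose $\ell$ singular values lie in $[1/\kappa,\kappa]$ is $\kappa$-regular. So is a map that applies to each coordinate a function $\phi$ with $\phi'\in[1/\kappa,\kappa]$ and $|\phi''|\le\kappa$. By the chain rule, a $\kappa_1$-regular map followed by a $\kappa_2$-regular map is $2\kappa_1^2\kappa_2$-regular. Networks of bounded depth built from such layers are therefore regular, with a constant that does not depend on the width.

The lower bound on the gradient can also come from noise. If $\Psi_0$ satisfies only the two upper bounds of Definition~\ref{def:model}, then $(z,z')\mapsto\Psi_0(z)+z'/\kappa$ is $2\kappa$-regular.

\begin{lemma}[Polynomials of a Regular Distribution]\label{lem:regular}
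Let $\Psi$ be $\kappa$-regular and $Z=\Psi(z)$. There is a number $K_0=(2\kappa)^{O_s(1)}\ge1$ such that the following hold for all polynomials $g$ of degree at most $s$, where $f=g\circ\Psi$.
\begin{enumerate}
\item[(a)] $\kappa^{-1}|\nabla g(Z)|\le|\nabla f(z)|\le\kappa|\nabla g(Z)|$ pointwise, and $\Var g(Z)\le\kappa^2\,\E|\nabla g(Z)|^2$.
\item[(b)] $\E|\nabla g(Z)|^2\le K_0\norm g^2$ and $\E(Nf)^2\le K_0\norm g^2$.
\item[(c)] If $g$ is a vector-valued linear family, then $\pE\,\E|g(Z)|^4\le K_0\,\pE\big(\E|g(Z)|^2\big)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $f$ and its first two derivatives grow at most polynomially, so $f$ lies in the domain of $N$. Part (a) follows from the chain rule and the Gaussian Poincar\'e inequality. We prove (b) and (c) by induction on $s$. The case $s=0$ is trivial. Let $K'$ be the constant for degree $s-1$.

(b) Put $b_j=\E|\nabla^jg(Z)|^2$. The induction hypothesis, applied to each partial derivative, gives $b_2\le K'b_1$. The chain rule gives $|\nabla^2f|\le\kappa^2|\nabla^2g(Z)|+\kappa|\nabla g(Z)|$. Hence
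\[
\E(Nf)^2=\E|\nabla f|^2+\E|\nabla^2f|^2\le K''b_1,\qquad K''=3\kappa^2+2\kappa^4K'.
\]
Then $b_1\le\kappa^2\,\E[fNf]\le\kappa^2\sqrt{b_0K''b_1}$. So $b_1\le\kappa^4K''b_0$, and both claims follow.

(c) Apply the variance bound in (a) to the polynomial $|g|^2$, whose coefficients have degree two. By Fact~\ref{fact:sos}, the following holds after applying $\pE$:
\[
\E|g|^4\le(\E|g|^2)^2+4\kappa^2\,\E|g|^2|\nabla g|^2\le(\E|g|^2)^2+\tfrac12\E|g|^4+8\kappa^4\,\E|\nabla g|^4 .
\]
By the induction hypothesis and (b),
\[
\pE\,\E|\nabla g|^4\le K'\,\pE(\E|\nabla g|^2)^2\le K'(\kappa^4K'')^2\,\pE(\E|g|^2)^2 .
\]
Rearranging gives (c).
\end{proof}

\section{Sum-of-Squares Toolkit}\label{sec:toolkit}

The first lemma says that multiplying by a polynomial of low degree costs only a polynomial factor in the degree of the other factor.

\begin{lemma}[Products of Polynomials]\label{lem:product}
Let $1\le t\le T$. Let $g\in\cP_t$ and $b\in\cP_T$ have coefficients that are linear in the indeterminates. Then
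\[
\pE\,\E(gb)^2\le4(8T)^t\,\pE\big[\E g^2\cdot\E b^2\big].
\]
\end{lemma}
\begin{proof}
Write $g=\sum_{j\le t}\ip{g_j,H_j}/\sqrt{j!}$. Multiplication by the coordinate $z_a$ equals $\partial_a^*+\partial_a$. Multiplication by a Hermite polynomial is the corresponding product with all the adjoints placed on the left~\cite{Jan97}. Thus
\[
gb=\sum_{j\le t}\sum_{i\le j}\frac1{\sqrt{j!}}\binom ji(\nabla^*)^iv_{ji},
\]
where $v_{ji}$ is the contraction of $g_j$ with $\nabla^{j-i}b$ along $j-i$ indices.

The operator $\nabla^i$ has norm at most $(2T)^{i/2}$ on $\cP_{T+i}$. By duality, $\E((\nabla^*)^iv)^2\le(2T)^i\,\E|v|^2$ for every tensor field $v$ of degree at most $T$. By Fact~\ref{fact:sos}(2) and (3),
\[
\pE\,\E|v_{ji}|^2\le\pE\big[|g_j|^2\,\E|\nabla^{j-i}b|^2\big]\le T^{j-i}\,\pE\big[\E g^2\cdot\E b^2\big].
\]
So each term satisfies $\tn{(\nabla^*)^iv_{ji}}^2\le(2T)^t\,\pE[\E g^2\cdot\E b^2]$. The coefficients in the double sum add up to at most $2^{t+1}$, and the triangle inequality finishes the proof.
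\end{proof}

\begin{lemma}[Linearization along the Semigroup]\label{lem:taylor}
Let $f$ be a polynomial, and let $R=f(\rho z+\sigma\xi)-f(z)-\sigma\nabla f(z)\cdot\xi$. Then $\E R^2\le5\tau^2\,\E(Nf)^2$. Consequently $\tn R^2\le5\tau^2\tn{Nf}^2$ for every linear family $f$.
\end{lemma}
\begin{proof}
If $f$ has Hermite level $j$, then $R$ has total level $j$ in $(z,\xi)$. So we may assume that $f$ has a single level $j$ and that $\E f^2=1$.

The part of $f(\rho z+\sigma\xi)$ of level $i$ in $\xi$ has squared norm $\binom ji\sigma^{2i}\rho^{2(j-i)}$. The parts with $i=0$ and $i=1$ are $\rho^jf(z)$ and $\sigma\rho^{j-1}\nabla f(z)\cdot\xi$. Since $\sigma^2\le2\tau$,
\[
\E R^2=(1-\rho^j)^2+j\sigma^2(1-\rho^{j-1})^2+\Pr[\mathrm{Bin}(j,\sigma^2)\ge2]\le\tau^2j^2+2\tau^2j^2+2\tau^2j^2 .
\]
The last claim follows from Fact~\ref{fact:sos}(1).
\end{proof}

\appendix

\section{Total Variation vs Polynomial Separation for Flows}\label{app:tv}

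We use two classical inequalities. If $\gamma'=e^\varphi\gamma$ is a probability measure with $\varphi$ smooth, then $\mathrm{KL}(\gamma'\|\gamma)\le\frac12\E_{\gamma'}|\nabla\varphi|^2$~\cite{Gro75}. For any two probability measures, $d_{\mathrm{TV}}\le1-\frac12e^{-\mathrm{KL}}$~\cite{BH79}.

\begin{proposition}[Comparable Moments Imply Overlap]\label{prop:tv}
Let $P$ and $P'$ be two flows of degree $r$, or two possibly degenerate Gaussians. If they are not $(2r^3,\Delta)$-separated, then $d_{\mathrm{TV}}(P,P')\le1-\frac12\exp(-r^2\Delta^4)$.
\end{proposition}
\begin{proof}
Two Gaussians with different supports are $(1,\Delta)$-separated for every $\Delta$. Two Gaussians with the same support are flows of degree one on that affine subspace. So it suffices to treat flows.

Let $F$ and $F'$ be the two generating maps. The Jacobian determinant of each is a polynomial whose reciprocal is also a polynomial, so it is constant. The map $F^{-1}$ therefore sends $P$ to $\gamma$ and sends $P'$ to $\gamma'=e^\varphi\gamma$, where
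\[
\varphi(z)=\tfrac12|z|^2-\tfrac12\big|(F')^{-1}(F(z))\big|^2+\text{const}.
\]
This polynomial has degree at most $2r^2$. If $b\in\cP_{2r^2}$, then $b\circ F^{-1}$ has degree at most $2r^3$. So $\norm b_\gamma$ and $\norm b_{\gamma'}$ are within a factor $\Delta$ of each other.

Let $J=\E_{\gamma'}|\nabla\varphi|^2$. All moments of $\gamma'$ are finite, so we may integrate by parts:
\[
J=\E_\gamma[\nabla e^\varphi\cdot\nabla\varphi]=\E_{\gamma'}[N\varphi]\le\Delta\norm{N\varphi}_\gamma\le\sqrt2\,r\Delta\big(\E_\gamma|\nabla\varphi|^2\big)^{1/2}\le\sqrt2\,r\Delta^2\sqrt J .
\]
Thus $J\le2r^2\Delta^4$, and so $\mathrm{KL}(P'\|P)=\mathrm{KL}(\gamma'\|\gamma)\le r^2\Delta^4$.
\end{proof}

\section{Typical Samples are Good with High Probability}\label{app:good}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Write the draws as $F(\Psi(z_i))$ with $z_i\sim\gamma$ independent. Put $s=pr$, $L(\theta)=(\kappa/\theta)^{C_s}$ and $T=\lceil L(\theta_0)\rceil$. Since $\ell\le m$, the space $\cS_T$ has dimension $M\le(m+1)^{T+2s+2}$. The hypothesis on $n$ gives $n\ge M^8$.

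Let $\phi(z)\in\R^M$ list the values of an orthonormal basis of $\cS_T$. Delete the draws with $|\phi(z_i)|^2>M\sqrt n$. Since $\E|\phi|^2=M$, the expected number of deletions is at most $\sqrt n$. The number of deletions exceeds $n^{3/4}$ with probability at most $n^{-1/4}$.

Let $Y_i=\phi(z_i)\phi(z_i)^\top$ if draw $i$ is kept, and $Y_i=0$ otherwise. Then $\E Y_i\preceq\mathrm{Id}$ and $\E\norm{Y_i}_F^2\le M^2\sqrt n$. By Chebyshev's inequality,
\[
\Pr\Big[\Big\lVert\frac1n\sum_i(Y_i-\E Y_i)\Big\rVert_F>1\Big]\le\frac{M^2}{\sqrt n}\le n^{-1/4}.
\]
Outside this event, $\frac1n\sum_iY_i\preceq2\,\mathrm{Id}$. The kept points are then $T$-dominated, and so is every subset of them.

For $q\in\cP_p$, the polynomial $g=q\circ F$ has degree at most $s$, depends linearly on $q$, and has $\norm g=\norm q_P$. Property (G1) is~\eqref{eq:dom} applied to $g\circ\Psi$. Property (G2), with $H=2K_0$, follows from~\eqref{eq:dom} applied to $g^2\circ\Psi$ together with Lemma~\ref{lem:regular}(c). Property (G3) is Theorem~\ref{thm:remez}.
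\end{proof}

\end{document}
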